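\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Br{\operatorname{Br}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\SL{\operatorname{SL}}
\newcommand\PGL{\operatorname{PGL}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\OO{\mathcal{O}}
\newcommand\Aff{\mathbb{A}}
\newcommand\PP{\mathbb{P}}
\newcommand\hR{\widehat{R}}

\begin{document}
\title{Principal bundles on singular surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every principal bundle for a simply connected semisimple group scheme is trivial over a semilocal ring of a surface over an algebraically closed field. The singularities are arbitrary and the group may be anisotropic. We also prove that period equals index for Azumaya algebras on every quasi-projective surface over such a field, which answers a question of Belkale and Fakhruddin. Together these results classify principal bundles for semisimple groups near any finite set of points. They show that the Brauer group is the only obstruction to the Grothendieck--Serre property of a singular surface.
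\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field. Two theorems govern principal bundles over the function field $K$ of a surface over $k$. The first is Serre's Conjecture II for $K$: bundles for simply connected semisimple $K$-groups are trivial. It was proved by de Jong, He and Starr \cite[\S1]{dJHS}, completing \cite{CGP}. The second is de Jong's theorem that period and index agree in $\Br(K)$ \cite{dJ1}; see \cite[Theorem 4.2.2.3]{Li} for periods divisible by the characteristic. On a \emph{smooth} surface the first theorem passes from $K$ to the local rings by the Grothendieck--Serre conjecture, proved in this setting in \cite{FP}. The second passes to the whole surface because reflexive sheaves are locally free.

Neither argument survives singularities. Belkale and Fakhruddin \cite{BF} showed that singularities of \emph{curves} do little harm. For surfaces they proved that generically trivial bundles are Zariski locally trivial when the normalization is smooth \cite[Theorem 1.6]{BF}. They also constructed normal surfaces carrying generically trivial $\PGL_m$-bundles that are not locally trivial, and asked for the least possible $m$ \cite[Remark 4.2]{BF}.

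We extend both theorems to all surfaces. A \emph{surface} is a quasi-projective $k$-scheme of dimension at most two, possibly reducible or non-reduced. A \emph{semilocal ring of a surface} is its semilocal ring at a finite set of points. The characteristic of $k$ is arbitrary.

\begin{theorem}\label{main}
Let $R$ be a semilocal ring of a surface, and $G$ a semisimple simply connected group scheme over $R$. Then every principal $G$-bundle over $R$ is trivial.
\end{theorem}

This follows from the case of fields and the next theorem, which is a form of the Grothendieck--Serre conjecture with no regularity hypothesis. Recall that a field has \emph{dimension $\leq 1$} if all its finite extensions have trivial Brauer group.

\begin{theorem}\label{GS}
Let $R$ be an excellent semilocal ring of dimension at most two with infinite residue fields. Suppose that $k(\mathfrak p)$ has dimension $\leq1$ for every non-minimal prime $\mathfrak p$. Then for every semisimple simply connected $R$-group scheme $G$ the map
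\[
H^1(R,G)\longrightarrow \prod_{\mathfrak p\ \mathrm{minimal}}H^1(k(\mathfrak p),G)
\]
is injective.
\end{theorem}

Theorem \ref{GS} also applies in mixed characteristic, for instance to semilocal rings of arbitrary flat curves over the Witt vectors of $k$.

The main idea is as follows. A generically trivial bundle is described by an element $g\in G(\hR[1/h])$, where $\hR$ is the completion along a divisor $h=0$. Over $\hR$ the group is quasi-split. We show that, outside a subset of codimension two, a quasi-split simply connected group is a unipotent torsor over an open subset of affine space. Since $\hR[1/h]$ has dimension one, $g$ can be moved off this subset, and it is then given by parameters that satisfy no equations. Moving the parameters along a line produces a bundle on $\PP^1_R$ joining the given bundle to the trivial one. This replaces the geometric presentation lemmas used for regular rings.

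Now let $G$ be a semisimple group over $k$, and $\mu$ the kernel of its simply connected cover. There is a characteristic class $\delta:H^1(X,G)\to H^2(X,\mu)$. Here and below, cohomology is taken in the fppf topology.

\begin{theorem}\label{PI}
For every surface $X$ and every semisimple $k$-group $G$, the map $\delta:H^1(X,G)\to H^2(X,\mu)$ is surjective. In particular, every element of order $n$ in $H^2(X,\Gm)$ is the class of an Azumaya algebra of degree $n$ on $X$.
\end{theorem}

Thus, in the question of \cite[Remark 4.2]{BF}, the least $m$ is the order of the Brauer class.

\begin{theorem}\label{class}
For every semilocal ring $R$ of a surface and every semisimple $k$-group $G$, the map $\delta:H^1(R,G)\to H^2(R,\mu)$ is bijective.
\end{theorem}

In Section \ref{apps} we deduce that the Grothendieck--Serre property holds at a point of a surface for all connected reductive $k$-groups if and only if it holds for the Brauer group. We also determine which twisted flag varieties over $R$ have sections.

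The period-index statement of Theorem \ref{PI} was known for strict normal crossings surfaces, with $n$ invertible, by \cite[Proposition 4.8]{AAIKL}. The existence of Azumaya algebras of \emph{some} degree is due to Gabber \cite{dJ2}, whose theorem we use; see also \cite{Sch}. Recent work on the Grothendieck--Serre conjecture concerns regular rings: Liu \cite{Liu} treats the unramified case, and Guo \cite{Guo} treats quasi-split groups in dimension two. Using a bundle on $\PP^1_R$, and a finite \'etale cover to make the group isotropic, goes back to \cite{FP}. Lemma \ref{cell} uses the generalized minors of \cite{FZ}, and plays the role that surjective stability for $K_1$ \cite{Stein} plays for Chevalley groups.

Our results stop at dimension two, and they take the case of fields as input. In particular they do not settle the question about curves over fields of cohomological dimension one raised in \cite[Remark 2.8]{BF}. Also, ``semilocal'' cannot be replaced by ``affine'' in Theorems \ref{main} and \ref{class}, even on the surface $\Gm^2$ \cite{GP}.

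\section{Proof of Theorems 1.1 and 1.2}

We use two known results.
\begin{enumerate}
\item[(S)] A connected reductive group over a field of dimension $\leq 1$ is quasi-split, and its principal bundles are trivial \cite{St}, \cite[8.6]{BS}.
\item[(P)] If $R$ is semilocal, $G$ is a reductive $R$-group scheme and $\mathcal E$ is a principal $G$-bundle on $\PP^1_R$, then $\mathcal E|_0\simeq\mathcal E|_\infty$. See \cite[\S3]{CF} or \cite[Theorem 1.2]{PS}.
\end{enumerate}

Suppose that $G$ is semisimple and simply connected over a semilocal ring, and has a Borel subgroup $B$. Then $B$ contains a maximal torus $T$, and $T$ is the Weil restriction of $\Gm$ from a finite \'etale algebra. Let $U$ and $U^-$ be the unipotent radicals of $B$ and of the opposite Borel subgroup $B^-$. Let $U'\subset U$ be the subgroup corresponding to the non-simple positive roots. The filtration by height exhibits $U$, $U^-$ and $U'$ as successive extensions of vector groups. For these facts see \cite[XXIV 3.13, XXVI 2.1--2.3]{SGA3}.

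\subsection{Free parameters in codimension one}

In this subsection $A$ is a Noetherian semilocal ring, and $G$ is a semisimple simply connected $A$-group scheme of constant type and rank $r\geq1$, with a chosen pair $T\subset B$.

\begin{lemma}\label{cell}
There are an open subscheme $G^\circ\subset G$, an open subscheme $\Omega\subset\Aff^{2r}_A$ and a morphism $\pi:G^\circ\to\Omega$ with the following properties.
\begin{enumerate}
\item[(a)] $G^\circ$ contains the identity section, and its complement has codimension at least two in every fibre of $G$.
\item[(b)] $\pi$ is a torsor under $U^-\times U'$, acting by left and right translation.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume first that $G$ is split and pinned, with simple roots $\alpha_i$ and fundamental weights $\omega_i$. Let $v_i$ be a highest weight vector of the Weyl module of highest weight $\omega_i$. Let $v_i^*$ be the coefficient of $v_i$ in the weight decomposition. Put $v_i'=y_iv_i$, where $y_i$ is the chosen basis of $\mathfrak g_{-\alpha_i}$. Define
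\[
\Delta_i(g)=v_i^*(gv_i),\qquad \Delta_i'(g)=v_i^*(gv_i'),\qquad
\pi=(\Delta_i,\Delta_i')_{1\leq i\leq r}.
\]
These functions are invariant under $U^-$ on the left and under $U'$ on the right.

On the Bruhat cell $B^-wB$, the function $\Delta_i$ is invertible if $s_i$ does not occur in a reduced word for $w$, and is zero otherwise. Let $G_i$ be the open set where $\Delta_j\neq0$ for all $j\neq i$, and put $G^\circ=\bigcup_i G_i$. The complement of $G^\circ$ consists of cells with $\ell(w)\geq2$, which gives (a).

The set $G_i=B^-B\cup B^-s_iB$ is the big cell $U_i^-\times L_i\times U_i$ of the minimal parabolic subgroup $L_iU_i$ attached to $\alpha_i$. Let $c_j:U\to\mathbb G_a$ be the homomorphism given by the $\alpha_j$-coordinate. For $g=u^-lu\in G_i$ and $j\neq i$, a comparison of weights gives
\begin{equation}\label{coord}
\Delta_i(g)=\Delta_i(l),\quad \Delta_i'(g)=\Delta_i'(l),\quad
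\Delta_j(g)=\omega_j(l),\quad \Delta_j'(g)=\omega_j(l)\,c_j(u).
\end{equation}

Since $G$ is simply connected, $l$ is uniquely a product $tx$ with $t\in\prod_{j\neq i}\alpha_j^\vee(\Gm)$ and $x$ in the subgroup $\SL_2$ attached to $\alpha_i$. The pair $(\Delta_i(l),\Delta_i'(l))$ is the first row of $x$, and the values $\omega_j(l)$ are the coordinates of $t$. These functions therefore identify $U_{-\alpha_i}\backslash L_i$ with $(\Aff^2\smallsetminus0)\times\Gm^{r-1}$. The functions $c_j$, $j\neq i$, identify $U_i/U'$ with $\Aff^{r-1}$.

As $U^-=U_i^-\rtimes U_{-\alpha_i}$, it follows from \eqref{coord} that $\pi$ makes $G_i$ a torsor under $U^-\times U'$ over
\[
\Omega_i=\{(x_j,x_j')_j:\ x_j\neq0\text{ for }j\neq i,\ \ (x_i,x_i')\neq(0,0)\}.
\]
Moreover $\pi^{-1}(\Omega_i)=G_i$. Taking $\Omega=\bigcup_i\Omega_i$ proves (b).

For general $G$, observe that $\Delta_i$ is characterized by $\Delta_i(u^-tu)=\omega_i(t)$. The function $\Delta_i'$ is its derivative along the left invariant vector field $y_i$. Viewed as a map to the vector bundle $\bigoplus_i(\OO\oplus\mathfrak g_{-\alpha_i}^\vee)$, the map $\pi$ thus depends only on $(G,B,T)$. So the whole construction descends from an \'etale cover splitting $G$. The descended vector bundle is free because $A$ is semilocal.
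\end{proof}

\begin{lemma}\label{param}
There are a homogeneous polynomial $e\in A[x_0,\dots,x_N]$ of positive degree, a vector $c\in A^{N+1}$ with $e(c)=1$, and an $A$-morphism
\[
\Phi:\{e\neq0\}\longrightarrow G
\]
from the open subscheme $\{e\neq 0\}\subset\Aff^{N+1}_A$, with the following property. Let $A'$ be an $A$-algebra, $h\in A'$ a nonzerodivisor, and $g\in G^\circ(A'[1/h])$. Then $g=\Phi(w)$ for some $w\in (A')^{N+1}$ such that $e(w)$ is a positive power of $h$.
\end{lemma}

\begin{proof}
Let $F_1(y),\dots,F_s(y)$ generate the ideal of the complement of $\Omega$, and put $f(y,b)=\sum b_jF_j(y)$. The scheme $\{f\neq0\}$ is affine and maps to $\Omega$. The pull back of the torsor $\pi$ to it therefore has a section $\psi$.

Identify the scheme $U^-\times U'$ with an affine space with coordinates $z$, and put $\Phi_0(y,b,z)=z\cdot\psi(y,b)$. If $g$ is a point of $G^\circ$ with values in a ring, the elements $F_j(\pi(g))$ generate the unit ideal. Hence $g=\Phi_0(y,b,z)$ with $y=\pi(g)$ and $f(y,b)=1$.

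Write $x=(x_1,\dots,x_N)$ for $(y,b,z)$, and set
\[
e(x_0,x)=x_0^{1+\deg f}f(x/x_0),\qquad \Phi(x_0,x)=\Phi_0(x/x_0).
\]
Given $g=\Phi_0(x)$ over $A'[1/h]$ with $f(x)=1$, take $w=(h^l,h^lx)$ with $l$ large. For $c$ take $(1,x)$, where $x$ is chosen in the same way for the identity of $G(A)$.
\end{proof}

\subsection{Triviality along a divisor and on its complement}

\begin{proposition}\label{key}
Let $R$ be a Noetherian semilocal ring of dimension at most two with infinite residue fields. Let $h$ be a nonzerodivisor in its Jacobson radical. Let $G$ be a semisimple simply connected $R$-group scheme which has a Borel subgroup over $R/h$. If a principal $G$-bundle $E$ is trivial over $R/h$ and over $R[1/h]$, then it is trivial.
\end{proposition}

\begin{proof}
We may assume that $X=\Spec R$ is connected and $G\neq1$. Put $Z=\Spec R/h$, and let $\hR$ be the $h$-adic completion of $R$.

Since $E$ is smooth, it has a section $s$ over $\hR$. Let $\sigma$ be a section over $R[1/h]$, and write $\sigma=sg$ with $g\in G(\hR[1/h])$. We call $g$ a \emph{transition element} of $E$. It may be multiplied on the left by any element of $G(\hR)$. Two bundles with a common transition element are isomorphic, because their scheme of isomorphisms is affine and $R=R[1/h]\times_{\hR[1/h]}\hR$.

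\smallskip
\emph{Step 1: there is a finite \'etale $X_1=\Spec R_1\to X$ which has a section over $Z$, and over which $G$ has a Borel subgroup.}

Let $\mathcal B\to X$ be the scheme of Borel subgroups. It is smooth and projective, of relative dimension $d$ say, and it has a section $z$ over $Z$. For a closed point $x\in X$, the scheme-theoretic intersection of $z(Z)$ with $\mathcal B_x$ is the rational point $z(x)$. Choose $n\geq2$ so large that any collection of sections of $\OO(n)$ on the closed fibres, vanishing at the points $z(x)$, lifts to a section on $\mathcal B$ vanishing on $z(Z)$.

By Bertini's theorem over the infinite fields $k(x)$, there are $d$ such collections whose common zero scheme in each $\mathcal B_x$ is \'etale over $k(x)$. Let $X_1$ be the common zero scheme of their lifts. It is proper over $X$ and \'etale along the closed fibres, hence finite \'etale. It contains $z(Z)$.

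Write $Z_1=z(Z)$. It is open and closed in $X_1\times_XZ$, so the $h$-adic completion of $R_1$ is a product $\hR\times C$. Fix $T\subset B$ over $R_1$, and let $G^\circ,e,c,\Phi$ be given by Lemmas \ref{cell} and \ref{param} for $A=R_1$. We view $\hR$ as an $R_1$-algebra by the first projection.

\smallskip
\emph{Step 2: we may assume $g\in G^\circ(\hR[1/h])$.}

For a semilocal ring $S$ and variables $t=(t_1,\dots,t_m)$, let $S(t)$ be the localization of $S[t]$ at the ideals $\mathfrak mS[t]$, with $\mathfrak m$ maximal. The hypotheses of the proposition pass from $R$ to $R(t)$, and we may base change the data of Step 1. If $E$ is trivial over $R(t)$, then it is trivial over $R$: the residue fields are infinite, so $t$ can be specialized.

Take $m=\dim G$. Over $\hR$, the big cell $U^-\times T\times U$ is isomorphic to a fibrewise dense open subscheme of $\Aff^m$. Its tautological point is an element $\gamma\in G(\hR(t))$.

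The locus where $\gamma g\notin G^\circ$ has codimension at least two in each fibre of the big cell over $\Spec\hR[1/h]$. It therefore consists of primes of height at least two. On the other hand, $\hR(t)$ has dimension at most two and $h$ lies in its Jacobson radical. So every prime of $\hR(t)[1/h]$ has height at most one. Hence $\gamma g\in G^\circ(\hR(t)[1/h])$.

The ring $\hR(t)$ maps to the $h$-adic completion of $R(t)$, and the image of $\gamma g$ is a transition element of $E_{R(t)}$. We replace $R$ by $R(t)$.

\smallskip
\emph{Step 3: making the parameters algebraic.}

By Lemma \ref{param}, $g=\Phi(w)$ with $w\in\hR^{N+1}$ and $e(w)=h^n$, $n\geq1$. For an integer $M>n$, choose $w_1\in R_1^{N+1}$ whose image in $(\hR\times C)^{N+1}$ is congruent to $(w,c)$ modulo $h^M$. Then $e(w_1)$ is $h^n$ times a unit in $\hR$, and is a unit in $C$. Since $R_1\to\hR\times C$ is faithfully flat,
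\begin{equation}\label{zeros}
\text{the zero set of $e(w_1)$ in $X_1$ is $Z_1$.}
\end{equation}

We claim that $g_1=\Phi(w_1)\in G(\hR[1/h])$ is a transition element of $E$ if $M$ is large. Take finitely many generators $\varphi$ of the coordinate algebra of $G$, each vanishing on the identity section. Each function $\varphi(\Phi(x')\Phi(x)^{-1})$ vanishes on the diagonal. So it has the form
\[
\bigl(e(x)e(x')\bigr)^{-l}\sum_j(x_j'-x_j)Q_j(x,x'),
\]
with polynomials $Q_j$ and with $l$ independent of $M$. For $M\geq2nl$, its value at $(x,x')=(w,w_1)$ lies in $\hR$. Hence $g_1g^{-1}\in G(\hR)$, which proves the claim.

\smallskip
\emph{Step 4: a bundle on $\PP^1_X$.}

For a unit $\theta\in R_1$, put $P(\tau)=e(w_1+\tau\theta c)\in R_1[\tau]$. Its leading coefficient $\theta^{\deg e}$ is a unit. So its zero scheme $W\subset\Aff^1_{X_1}$ is finite over $X$. We choose $\theta$ so that $W\to\Aff^1_X$ is a closed immersion.

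To do so, let $\bar x$ be a geometric point over a closed point $x\in X$, and let $\bar x_1,\dots,\bar x_\nu$ be the points of $X_1$ above it. By Nakayama's lemma and the Chinese remainder theorem, it suffices that the root sets of $P$ at the $\bar x_j$ be pairwise disjoint, for every $x$. The root set at $\bar x_j$ is $\theta(\bar x_j)^{-1}\Sigma_j$, where $\Sigma_j$ is a finite set independent of $\theta$. By \eqref{zeros}, only one of the $\Sigma_j$ contains $0$. Disjointness is therefore a non-empty open condition on $(\theta(\bar x_j))_j\in\Gm^\nu$. Since $k(x)$ is infinite, the units of $R_1\otimes k(x)$ are Zariski dense in this torus. So the condition can be met at all closed points at once.

Let $W'\subset\Aff^1_X$ be the image of $W$. It is finite over $X$, hence closed in $\PP^1_X$. Its inverse image in $\Aff^1_{X_1}$ is finite \'etale over $W'$, and $W$ is a section. So the inverse image is a disjoint union $W\sqcup W''$. Put $Y=\Aff^1_{X_1}\smallsetminus W''$. Then $Y\to\PP^1_X$ is \'etale and is an isomorphism over $W'$.

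Glue the trivial bundles on $Y$ and on $\PP^1_X\smallsetminus W'$ by the element
\[
\Phi(w_1+\tau\theta c)\in G(Y\smallsetminus W).
\]
This gives a principal $G$-bundle $\mathcal E$ on $\PP^1_X$ which is trivial along $\tau=\infty$.

By \eqref{zeros}, the fibre of $W'$ over $\tau=0$ has support $Z$. The fibre $Y_0$ is an open neighbourhood of $Z_1$ in $X_1$, so $\Spec\hR\to X_1$ factors through $Y_0$. Thus $\mathcal E|_0$ has the transition element $\Phi(w_1)=g_1$, and $\mathcal E|_0\simeq E$ by Step 3. By (P), $E$ is trivial.
\end{proof}

\subsection{End of the proofs}

The next lemma adapts the conductor argument of \cite[\S2]{BF} to non-constant groups.

\begin{lemma}\label{curve}
Let $S$ be an excellent semilocal ring of dimension at most one, such that $k(\mathfrak p)$ has dimension $\leq1$ for every prime $\mathfrak p$. Then every reductive $S$-group scheme $G$ has a Borel subgroup. If $G$ is semisimple and simply connected, every principal $G$-bundle over $S$ is trivial.
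\end{lemma}

\begin{proof}
The scheme $\mathcal B$ of Borel subgroups is smooth, so we may assume that $S$ is reduced. Let $\widetilde S$ be the normalization and $\mathfrak c$ the conductor. The ring $S/\mathfrak c$ is Artinian. By (S) and smoothness, $\mathcal B$ has a section $b$ over it.

By (S) again, each generic fibre of $\mathcal B$ is the flag variety of a quasi-split group. It contains an affine space as a dense open subset, and so satisfies weak approximation. Lift $b$ to the completions of $\widetilde S$ at the primes containing $\mathfrak c$, and approximate these lifts by a rational section. By properness we obtain a section over $\widetilde S$ which agrees with $b$ modulo $\mathfrak c$. Its image lies in an affine open subset of $\mathcal B$, and $S=\widetilde S\times_{\widetilde S/\mathfrak c}S/\mathfrak c$. So it descends to $S$.

For the last assertion, choose a Borel subgroup $B\subset G$. If $E$ is a principal $G$-bundle, then $E/B$ is the scheme of Borel subgroups of $\operatorname{Aut}(E)$, and so has a section. Principal $B$-bundles over $S$ are trivial by the structure of $U$ and $T$ recalled above.
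\end{proof}

\begin{proof}[Proof of Theorem \ref{GS}]
By twisting $G$, it suffices to show that a bundle $E$ which is trivial at the minimal primes is trivial. Since $E$ is smooth, we may assume that $R$ is reduced and connected. We may also assume that $R$ is not a field. Then no maximal ideal is minimal, so the Jacobson radical contains a nonzerodivisor.

The bundle is trivial over the total ring of fractions. It is therefore trivial over $R[1/h]$ for some nonzerodivisor $h$ in the Jacobson radical. Every prime containing $h$ is non-minimal. By Lemma \ref{curve}, $G$ has a Borel subgroup over $R/h$ and $E$ is trivial over $R/h$. Now apply Proposition \ref{key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The residue fields of $R$ at non-minimal primes are finitely generated of transcendence degree at most one over $k$. They have dimension $\leq1$ by Tsen's theorem. At the minimal primes every principal $G$-bundle is trivial, by \cite[\S1]{dJHS} in transcendence degree two and by (S) otherwise. So Theorem \ref{GS} applies.
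\end{proof}

\section{Proof of Theorems 1.3 and 1.4}

We use twisted sheaves as in \cite{Li}. Let $\mathcal X\to X$ be a $\mu_n$-gerbe over a surface. A \emph{twisted bundle} is a vector bundle on $\mathcal X$ on which $\mu_n$ acts by the standard character. The determinant of a twisted bundle of rank $n$ is a line bundle on $X$. We need three known facts.
\begin{enumerate}
\item[(T1)] There is a twisted bundle of everywhere positive rank \cite{dJ2}. Twisted sheaves may thus be identified with modules over an Azumaya algebra. Since $X$ has an ample line bundle, every perfect twisted complex is quasi-isomorphic to a bounded complex of twisted bundles.
\item[(T2)] There is a twisted line bundle on every closed subscheme of $X$ of dimension at most one, since $H^2(-,\Gm)$ vanishes on curves over $k$ \cite[Corollaire 1.2]{Gr}.
\item[(T3)] There is a twisted vector space of rank $n$ over the residue field of every point of $X$. This is the period-index theorem \cite{dJ1}, \cite[Theorem 4.2.2.3]{Li}.
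\end{enumerate}

We also use the following form of an argument of Serre.

\begin{lemma}\label{serre}
Let $Y$ be a Noetherian $k$-scheme of dimension at most one. A globally generated vector bundle of rank at least two on $Y$ has a nowhere vanishing section.
\end{lemma}

\begin{proof}
A $k$-vector space is not a finite union of proper subspaces. So there is a section $s_1$ which is non-zero at the generic points. There is also a section $s_2$ which is independent of $s_1$ at the generic points, and non-zero at the finitely many zeros of $s_1$. The two sections are dependent at only finitely many points, and at each of these $s_1+as_2$ vanishes for at most one $a\in k$.
\end{proof}

\begin{proposition}\label{twisted}
Every $\mu_n$-gerbe over a surface $X$ carries a twisted bundle of rank $n$ with trivial determinant.
\end{proposition}

\begin{proof}
We may assume that $n\geq2$ and that $X$ is connected.

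\smallskip
\emph{Step 1: such a bundle exists outside a nowhere dense finite set.}

Projective modules over an Azumaya algebra lift along nilpotent thickenings. So (T3) gives a twisted bundle $V$ of rank $n$ with trivialized determinant on a dense open subset. We may take this subset to be $X_s=\{s\neq0\}$, for a section $s$ of an ample line bundle.

Let $Z$ be the zero scheme of $s$. Choose an affine open $\Spec A$ which contains the generic points of $Z$, and on which the line bundle is trivial. Let $h\in A$ correspond to $s$. The set $F=Z\smallsetminus\Spec A$ is finite.

Let $\widehat A$ be the $h$-adic completion. By (T2) there is a twisted line bundle over $A/h$. It lifts to a twisted line bundle $\ell$ over $\widehat A$. Put
\[
M=\ell^{\oplus(n-1)}\oplus\ell^{\otimes(1-n)}.
\]
This is a twisted bundle of rank $n$ with trivialized determinant.

The ring $\widehat A[1/h]$ has dimension at most one. By Serre's splitting theorem \cite{Se}, projective modules over it are determined by rank and determinant. Applying this to $V\otimes\ell^{-1}$ and $M\otimes\ell^{-1}$ gives $V\simeq M$ over $\widehat A[1/h]$. After scaling one summand of $M$ by a unit, the isomorphism respects the trivializations of the determinants. By formal gluing, $V$ extends to a twisted bundle with trivial determinant on $X\smallsetminus F$.

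\smallskip
\emph{Step 2: $V$ extends to a perfect twisted complex on $X$.}

Let $x\in F$, and let $Y_x$ be the punctured spectrum of the henselization $\OO_{X,x}^h$. There is a twisted line bundle $\ell_x$ over $\OO^h_{X,x}$. The scheme $Y_x$ is quasi-affine of dimension at most one, and $V\otimes\ell_x^{-1}$ is a vector bundle on it with trivial determinant.

By repeated use of Lemma \ref{serre}, this bundle is a successive extension of trivial line bundles. Its class in $K_0(Y_x)$ is therefore that of $\OO^{\oplus n}$. By Thomason's extension theorem \cite[5.2.2]{TT}, it extends to a perfect complex over $\OO_{X,x}^h$.

Tensor this complex with $\ell_x$, and spread it out to an \'etale neighbourhood of $x$ that is an isomorphism over $x$. Perfect complexes satisfy \'etale descent, so these extensions glue with $V$.

\smallskip
\emph{Step 3: there is a twisted bundle of rank $n$ on $X$.}

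By (T1), the complex of Step 2 is a bounded complex of twisted bundles. Let $W_0$ and $W_1$ be the sums of its even and odd terms. Then $\operatorname{rk}W_0-\operatorname{rk}W_1=n$.

For $m$ large, the untwisted bundle $\mathcal{H}om(W_1(-m),W_0)$ is globally generated. In each of its fibres, the non-injective maps have codimension at least $n+1>\dim X$. A general global section is thus injective on every fibre. Its cokernel $V'$ is a twisted bundle of rank $n$.

\smallskip
\emph{Step 4: correcting the determinant.}

Let $D\subset X$ be an effective Cartier divisor. By (T2) there is a twisted line bundle $\ell$ on $D$. By Lemma \ref{serre}, there is a surjection $V'|_D\to\ell(m)$ for $m$ large. The kernel of $V'\to\ell(m)$ is a twisted bundle of rank $n$ with determinant $(\det V')(-D)$.

The same construction applied to the dual bundle, on the opposite gerbe, changes the determinant by $\OO(D)$ instead. Every line bundle on $X$ is a difference of effective Cartier divisors. So the determinant can be made trivial.
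\end{proof}

\begin{proof}[Proof of Theorem \ref{PI}]
Let $\widetilde G$ be the simply connected cover of $G$. Let $I$ be the set of nodes $i$ of its Dynkin diagram such that $\omega_i$ is not in the root lattice. In Bourbaki's numbering, $I$ consists of:
\begin{itemize}
\item all nodes in type $A_r$, and the node $r$ in type $B_r$;
\item the odd nodes in type $C_r$;
\item the odd nodes $i\leq r-2$, together with $r-1$ and $r$, in type $D_r$;
\item the nodes $1,3,5,6$ in type $E_6$, and $2,5,7$ in type $E_7$;
\item no nodes in types $E_8$, $F_4$ and $G_2$.
\end{itemize}
In every case the components of $I$ have type $A$. So the derived group $H$ of the corresponding Levi subgroup of $\widetilde G$ is a product $\prod_j\SL_{n_j}$.

The weights $\omega_i$ with $i\notin I$ are trivial on $\mu$. Hence $\mu\subset\prod_{i\in I}\alpha_i^\vee(\Gm)\subset H$. As $\mu$ is central, it lies in $\prod_j\mu_{n_j}$.

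Let $\mathcal X$ be a $\mu$-gerbe representing a given class in $H^2(X,\mu)$. Apply Proposition \ref{twisted} to the $\mu_{n_j}$-gerbes induced from $\mathcal X$. Pulling back gives a principal $H$-bundle on $\mathcal X$, on which $\mu$ acts through the inclusion $\mu\subset H$. The associated $H/\mu$-bundle descends to $X$, and its gerbe of liftings to $H$ is $\mathcal X$. The induced $G$-bundle has the given class.

For the last assertion, take $G=\PGL_n$ and use the Kummer sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
A class in $H^2(R,\mu)$ spreads out to an affine open subset of the surface. So $\delta$ is surjective by Theorem \ref{PI}.

Let $E$ be a principal $G$-bundle over $R$, and let ${}^E\widetilde G$ be the twist of $\widetilde G$ by $E$. By twisting, the fibre of $\delta$ through $E$ is the image of $H^1(R,{}^E\widetilde G)$ \cite[IV.4.2--4.3]{Gi}. This set is a point by Theorem \ref{main}.
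\end{proof}

\begin{remark}
Even for the constant group $G$, this argument needs Theorem \ref{main} for non-constant groups that are generically anisotropic. For $G=\PGL_n$, the group ${}^E\widetilde G$ is $\SL_1$ of an Azumaya algebra which may be a division algebra at the generic points.
\end{remark}

\section{Applications}\label{apps}

Throughout this section $R$ is a semilocal ring of a surface. A bundle or Brauer class over $R$ is \emph{generically trivial} if it is trivial over $k(\mathfrak p)$ for every minimal prime $\mathfrak p$. Let $\Br_0(R)\subset\Br(R)$ be the subgroup of generically trivial classes.

\begin{corollary}\label{GSiff}
\begin{enumerate}
\item[(a)] Let $G$ be a semisimple $k$-group with $\mu\simeq\prod_j\mu_{n_j}$. The isomorphism classes of generically trivial principal $G$-bundles over $R$ are in bijection with $\prod_j\Br_0(R)[n_j]$.
\item[(b)] Generically trivial principal bundles over $R$ are trivial for all connected reductive $k$-groups if and only if $\Br_0(R)=0$.
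\end{enumerate}
\end{corollary}

\begin{proof}
Since $\Pic(R)=0$, we have $H^2(R,\mu_n)=\Br(R)[n]$, and likewise over the residue fields. Theorem \ref{class} applies to $R$ and to the fields $k(\mathfrak p)$. This gives (a), and hence the ``only if'' part of (b).

Conversely, suppose $\Br_0(R)=0$. Let $G$ be connected reductive, with derived group $G'$. Then $G/G'$ is a split torus, so every $G$-bundle $E$ over $R$ is induced from a $G'$-bundle $E'$.

A maximal torus of $G$ surjects onto $G/G'$, with kernel a split torus. So $G(K)\to(G/G')(K)$ is surjective for every field $K\supset k$. It follows that $E'$ is generically trivial if $E$ is. By (a), $E'$ is then trivial.
\end{proof}

Thus the examples of \cite[\S4.1]{BF}, which come from the Brauer group, illustrate the only way in which Zariski local triviality can fail on a surface.

The next statement extends to singular semilocal rings the theorem of \cite{dJHS} on rational points of twisted flag varieties. Let $G$ be a semisimple $k$-group and $P$ a standard parabolic subgroup. Let $J$ be the set of nodes outside its Levi subgroup. For a principal $G$-bundle $E$ over $R$, let $\beta_j(E)\in\Br(R)$ be the image of $\delta(E)$ under $\omega_j:\mu\to\Gm$.

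\begin{corollary}\label{flag}
The scheme $E/P$ has a section over $R$ if and only if $\beta_j(E)=0$ for all $j\in J$.
\end{corollary}

\begin{proof}
Let $\widetilde P\subset\widetilde G$ be the inverse image of $P$. For $j\in J$, the weight $\omega_j$ is a character of $\widetilde P$. So a reduction of $E$ to $P$ forces $\beta_j(E)=0$.

Conversely, let $H$ be the derived group of the Levi subgroup of $\widetilde P$, and put $\mu'=\mu\cap H$. The characters $\omega_j$, $j\in J$, embed $\mu/\mu'$ in $\Gm^J$. The quotient is a split torus. Since $\Pic(R)=0$, the map $H^2(R,\mu/\mu')\to H^2(R,\Gm)^J$ is injective.

If the $\beta_j(E)$ vanish, $\delta(E)$ therefore comes from $H^2(R,\mu')$. By Theorem \ref{class}, applied to the semisimple group $H/\mu'\subset P$, there is a principal $H/\mu'$-bundle whose induced $G$-bundle has class $\delta(E)$. By Theorem \ref{class} for $G$, the induced bundle is $E$.
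\end{proof}

Finally, two consequences of the Tsen--Lang theorem for function fields of surfaces remain true over $R$, whatever its singularities.

\begin{corollary}
\begin{enumerate}
\item[(a)] For every Azumaya $R$-algebra $\mathcal A$, the reduced norm $\mathcal A^\times\to R^\times$ is surjective.
\item[(b)] If $\operatorname{char}k\neq2$, every non-degenerate quadratic form of rank at least five over $R$ has a unimodular isotropic vector.
\end{enumerate}
\end{corollary}

\begin{proof}
The cokernel in (a) injects into $H^1(R,\SL_1(\mathcal A))$, which is trivial by Theorem \ref{main}.

For (b), diagonalize the form and pass to a subform of rank five. After scaling, it comes from a principal $\operatorname{SO}_5$-bundle. The weight $\omega_1$ of the vector representation is trivial on $\mu$. So the associated quadric has a section by Corollary \ref{flag}.
\end{proof}

\end{document}
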